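\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}

\begin{document}
\title[Firey's problem]{The solution to Firey's uniqueness problem for sums of area measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A problem going back to Firey asks whether a convex body $K\subset\R^{n+1}$ is determined up to translation by a linear combination $\sum_{j=1}^n\alpha_jS_j(K,\cdot)$ of its area measures. Recently, a positive answer was given for bodies of class $C^2_+$ and log-concave coefficients.

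In this paper, we solve the problem for all real coefficients and without any regularity assumption. Uniqueness holds for bodies with interior points if and only if, up to a common sign, the sequence $(\alpha_1,2\alpha_2,\dots,n\alpha_n)$ is nonnegative, log-concave and has no internal zeros. For all other nonnegative coefficients, the degree theory yields origin-symmetric and real analytic counterexamples. In particular, $S_1+S_3$ does not determine a convex body in $\R^4$.
\end{abstract}

\maketitle

\section{Introduction}

The area measures are the data of the Minkowski and Christoffel problems, and the theorem of Alexandrov \cite{Al37} and Fenchel-Jessen \cite{FJ38} that each of them determines a convex body is one of the basic results of the Brunn-Minkowski theory. In integral geometry, however, one usually meets a linear combination of area measures rather than a single one. This led Firey \cite{Fi74} to a uniqueness question, which we describe after recalling some notions from Chapters 4 and 5 of \cite{Sch14}.

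A convex body is a nonempty compact convex set $K\subset\R^{n+1}$, $n\geq2$. We write $h_K$ for its support function, $B$ for the unit ball and $V$ for the mixed volume. The symbol $K[j]$ means that $K$ is repeated $j$ times.

\begin{definition}
For $0\leq j\leq n$, the $j$-th area measure of $K$ is the Borel measure $S_j(K,\cdot)$ on $\Sn$ such that, for all convex bodies $X$,
\[
V(X,K[j],B[n-j])=\frac1{n+1}\int_{\Sn}h_X\,dS_j(K,\cdot).
\]
For $\alpha=(\alpha_1,\dots,\alpha_n)\in\R^n$, we set $S_\alpha(K,\cdot)=\sum_{j=1}^n\alpha_jS_j(K,\cdot)$.
\end{definition}

Let $\nabla$ be the Levi-Civita connection of $\Sn$. If $K$ is of class $C^2_+$ and $h=h_K$, then the matrix $W[h]=\nabla^2h+hI$ is positive definite, and $S_\alpha(K,\cdot)$ has the density
\begin{equation}\label{F}
F(h)=\sum_{j=1}^n\alpha_j\binom nj^{-1}\sigma_j(W[h]),
\end{equation}
where $\sigma_j$ is the $j$-th elementary symmetric function of the eigenvalues.

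In Firey's work, the coefficients come from a second convex body. In its general form, the question is the following (see \cite{CM26,GZ21,Iv23}).

\begin{problem}\label{Firey}
Let $\alpha\in\R^n\setminus\{0\}$. If two convex bodies $K,L\subset\R^{n+1}$ with interior points satisfy
\begin{equation}\label{Eq}
S_\alpha(K,\cdot)=S_\alpha(L,\cdot),
\end{equation}
must $L$ be a translate of $K$?
\end{problem}

The main case is that of nonnegative coefficients, where the operator \eqref{F} is elliptic. If only one coefficient is nonzero, the answer is the Alexandrov-Fenchel-Jessen theorem. For $n=2$, uniqueness for smooth bodies follows from a theorem of Alexandrov, and general bodies were treated by Schneider \cite{Sch76}. In higher dimensions, Guan-Zhang \cite{GZ21} studied a related class of equations and recorded the problem as open, and Ivaki \cite{Iv23} proved the uniqueness of smooth even solutions in the isotropic case. To state the strongest result that we know of, we fix the following convention.

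\begin{definition}
A finite sequence $(a_j)$ is called log-concave if its terms are nonnegative, $a_j^2\geq a_{j-1}a_{j+1}$ for every interior index $j$, and it has no internal zeros, i.e. its positive terms are consecutive.
\end{definition}

\begin{theorem}[Cabezas-Moreno \cite{CM26}]\label{CM}
Problem \ref{Firey} has a positive answer if $K$ and $L$ are of class $C^2_+$ and the coefficients form a log-concave sequence.
\end{theorem}

The difficulty is that $S_\alpha$ is not homogeneous under dilations, so that the classical argument by Minkowski type inequalities is not available. The horospherical Minkowski problem has the same defect. For that problem, Chen \cite{Ch23} replaced homogeneity by the degree theory \cite{Li89} in the class of even functions. The linearized operator at a constant solution has exactly one positive eigenvalue, so the degree is $-1$, and this value is carried along a homotopy.

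We apply this idea to Problem \ref{Firey}. It turns out that uniqueness holds precisely when the number of positive eigenvalues stays equal to one on the whole cone of convex bodies, and this gives a complete answer.

\begin{theorem}\label{Main}
Problem \ref{Firey} has a positive answer if and only if the sequence
\begin{equation}\label{seq}
(\alpha_1,\,2\alpha_2,\,\dots,\,n\alpha_n)
\end{equation}
or its negative is log-concave. More precisely, for $\alpha\neq0$ we have:
\begin{enumerate}
\item Assume that \eqref{seq} is log-concave, and let $p=\min\{j:\alpha_j>0\}$. If two convex bodies satisfy \eqref{Eq} and $\dim K\geq p+1$, then $L$ is a translate of $K$.
\item Assume that all $\alpha_j\geq0$ and \eqref{seq} is not log-concave. Then \eqref{Eq} holds for two distinct origin-symmetric convex bodies with real analytic boundaries of positive curvature.
\item Assume that the $\alpha_j$ take both signs. Then \eqref{Eq} holds for two distinct origin-symmetric convex bodies with interior points.
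\end{enumerate}
\end{theorem}

Since the sequence $(j)$ is log-concave, part (1) contains Theorem \ref{CM}. It also removes the regularity assumption, and it covers sequences which are not log-concave, such as $\alpha_j=1/j$. Part (2) shows that ellipticity is not enough for uniqueness in any dimension $n\geq3$. For example, for nonnegative coefficients in $\R^4$, uniqueness holds if and only if $4\alpha_2^2\geq3\alpha_1\alpha_3$.

The combinations produced by averaging over rotations always fall under part (1).

\begin{corollary}\label{Cor}
Let $C\subset\R^{n+1}$ be a fixed convex body, and let $d\rho$ be the Haar probability measure on $SO(n+1)$. Then every convex body $K$ with interior points is determined up to translation by the measure $\int_{SO(n+1)}S_n(K+\rho C,\cdot)\,d\rho$.
\end{corollary}

Let us comment on the other sources of the proof. The upper bound for the number of positive eigenvalues is the generalized Alexandrov-Fenchel inequality of Ross-S\"uss-Wannerer \cite{RSW}, which rests on the work of Br\"and\'en-Huh \cite{BH20}. We need no information about its equality cases. Instead, we minimize along rays, in the manner of Nehari \cite{Ne60}, and then lower the order of the equation by one, as in the classical case of a single area measure. Lemma \ref{Level} adapts a device of Ross-Toma \cite{RT23}, who also observed that the Hodge-Riemann property of cohomology classes can be lost under positive linear combinations. That a change of index produces new solutions is the bifurcation principle of Krasnosel'skii \cite{Kr64}.

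\begin{remark}
For $p\geq2$, the bound $\dim K\geq p+1$ in part (1) is optimal. Indeed, all convex bodies of the same $p$-dimensional volume in a fixed $p$-dimensional subspace have the same measure $S_\alpha$.
\end{remark}

Sect. 2 contains the eigenvalue estimates. In Sect. 3, we reduce the order of the equation \eqref{Eq}. Theorem \ref{Main} and Corollary \ref{Cor} are proved in Sect. 4.

\section{The eigenvalue estimates}

In Sect. 2 and Sect. 3, we assume that $\alpha\neq0$ and all $\alpha_j\geq0$, and we write
\[
a_j=j\alpha_j,\qquad p=\min\{j:\alpha_j>0\},\qquad q=\max\{j:\alpha_j>0\}.
\]
We identify a convex body with its support function. The mixed volume extends multilinearly to the vector space $\mathcal D$ of differences of support functions, which contains $C^2(\Sn)$ and is dense in $C(\Sn)$. Recall that mixed volumes of convex bodies are nonnegative, and that $V(M[j],B[n+1-j])>0$ if and only if $\dim M\geq j$.

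Consider the polynomial functional on $\mathcal D$
\[
\Phi_\alpha(M)=\sum_{j=1}^n\frac{\alpha_j}{j+1}V(M[j+1],B[n-j]).
\]
Its first two derivatives at a convex body $M$ are
\begin{align}
D\Phi_\alpha(M)X&=\sum_{j=1}^n\alpha_jV(X,M[j],B[n-j])
=\frac1{n+1}\int_{\Sn}X\,dS_\alpha(M,\cdot),\label{D1}\\
Q^\alpha_M(X,Y)&=\sum_{j=1}^na_jV(X,Y,M[j-1],B[n-j]).\label{D2}
\end{align}
Thus \eqref{Eq} is equivalent to $D\Phi_\alpha(K)=D\Phi_\alpha(L)$. We also need
\[
\Psi(M)=D\Phi_\alpha(M)B=\sum_{j=1}^n\alpha_jV(M[j],B[n+1-j]).
\]
With $\alpha'=(2\alpha_2,3\alpha_3,\dots,n\alpha_n,0)$, we have $\Psi(M)=\alpha_1V(M,B[n])+\Phi_{\alpha'}(M)$. Hence
\begin{equation}\label{Psi}
D\Psi(M)X=Q^\alpha_M(X,B),\qquad D^2\Psi(M)=Q^{\alpha'}_M.
\end{equation}

We say that a symmetric bilinear form has at most one positive eigenvalue if it is not positive definite on any two-dimensional subspace. The following standard fact will be used three times.

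\begin{lemma}\label{Ker}
Let $Q$ have at most one positive eigenvalue. If $Q(X,X)>0$ and $Q(X,Y)=Q(Y,Y)=0$, then $Q(Y,\cdot)=0$.
\end{lemma}

\begin{proof}
The form $Q$ is negative semidefinite on $X^\perp=\{Z:Q(X,Z)=0\}$. By the Cauchy-Schwarz inequality, $Q(Y,\cdot)$ vanishes on $X^\perp$. It also vanishes at $X$, and the whole space is $\R X\oplus X^\perp$.
\end{proof}

The next lemma is the two-variable case of the generalized Alexandrov-Fenchel inequality in \cite{RSW}.

\begin{lemma}[Ross-S\"uss-Wannerer]\label{AF}
Let $(b_0,\dots,b_d)$ be log-concave, and let $C_1,C_2$ be convex bodies in $\R^{d+2}$. Then the form
\[
Q(X,Y)=\sum_{m=0}^db_mV(X,Y,C_1[m],C_2[d-m])
\]
on differences of support functions has at most one positive eigenvalue. In particular, so does $Q^\alpha_M$ for every convex body $M$, if $(a_j)$ is log-concave.
\end{lemma}

\begin{proof}
For the reader's convenience, we derive the lemma from the following results of \cite{BH20} on Lorentzian polynomials.
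\begin{itemize}
\item[(a)] Volume polynomials of convex bodies are Lorentzian (Theorem 4.1). The Hessian of a Lorentzian quadratic form has at most one positive eigenvalue, by definition.
\item[(b)] The polynomial $\sum_ic_i\frac{x^iy^{e-i}}{i!(e-i)!}$ is Lorentzian if $(c_i)$ is log-concave (Example 2.26).
\item[(c)] Products, and linear substitutions with nonnegative coefficients, preserve the Lorentzian property (Corollary 2.32 and Theorem 2.10).
\item[(d)] A homogeneous linear operator $T$ on polynomials of degree at most $k$ in each variable $w_i$ preserves the Lorentzian property if its symbol $T\big(\prod_i(w_i+w_i')^k\big)$ is Lorentzian in $(w,w')$ (Theorem 3.2).
\end{itemize}
Given convex bodies $X_1,\dots,X_r$, let
\[
f(z,x,y)=\mathrm{Vol}\Big(\sum_iz_iX_i+xC_1+yC_2\Big),\qquad T=\sum_{m}b_m\partial_x^m\partial_y^{d-m}.
\]
For $k=d+2$, the symbol of $T$ is
\[
(k!)^2\prod_i(z_i+z_i')^k\sum_mb_m\frac{(x+x')^{k-m}(y+y')^{k-d+m}}{(k-m)!\,(k-d+m)!},
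\]
which is Lorentzian by (b) and (c). By (a) and (d), the quadratic form $Tf$ is Lorentzian. Its Hessian in $z$ is the matrix $k!\,Q(X_i,X_j)$, which therefore has at most one positive eigenvalue. Since the bodies $X_i$ are arbitrary, the lemma follows.
\end{proof}

Applying Lemma \ref{AF} in one more dimension, we obtain a convexity property of the level sets of $\Psi$.

\begin{lemma}\label{Level}
Assume that $(a_j)$ is log-concave, and let $M$ be a convex body with $\dim M\geq p+1$. If $X\in\mathcal D$ and $D\Psi(M)X=0$, then $D^2\Psi(M)(X,X)\leq0$.
\end{lemma}

\begin{proof}
We view $\R^{n+1}$ as a hyperplane in $\R^{n+2}$. Let $J$ be a unit segment orthogonal to it, and let $\widetilde V$ be the mixed volume in $\R^{n+2}$. By Lemma \ref{AF} for the sequence $(a_1,\dots,a_n,0)$, the form
\[
\widetilde Q(Y,Z)=(n+2)\sum_{j=1}^na_j\widetilde V\big(Y,Z,(M+J)[j-1],B[n+1-j]\big)
\]
has at most one positive eigenvalue. A mixed volume of copies of $J$ and bodies in $\R^{n+1}$ vanishes unless $J$ occurs exactly once, and
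\[
(n+2)\widetilde V(J,K_1,\dots,K_{n+1})=V(K_1,\dots,K_{n+1}).
\]
So we have for $Y\in\mathcal D$
\[
\widetilde Q(J,J)=0,\qquad\widetilde Q(J,Y)=D\Psi(M)Y,\qquad\widetilde Q(Y,Y)=D^2\Psi(M)(Y,Y).
\]
If $\widetilde Q(X,X)>0$, then Lemma \ref{Ker} gives $\widetilde Q(J,\cdot)=0$. This is impossible, since
$\widetilde Q(J,B)\geq a_pV(M[p-1],B[n+2-p])>0$.
\end{proof}

Now we show that a second positive eigenvalue appears as soon as log-concavity fails.

\begin{lemma}\label{Two}
Assume that $(a_j)$ is not log-concave. Then there exist an integer $2\leq m\leq n-1$ and an ellipsoid $E$ with
\[
h_E(x',x'')=\sqrt{t^2|x'|^2+\varepsilon^2|x''|^2},\qquad(x',x'')\in\R^m\times\R^{n+1-m},
\]
where $t,\varepsilon>0$, such that
\begin{equation}\label{det}
Q^\alpha_E(E,E)\,Q^\alpha_E(B,B)-Q^\alpha_E(E,B)^2>0.
\end{equation}
\end{lemma}

\begin{proof}
There is an index $2\leq m\leq n-1$ for which one of the following holds:
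\begin{itemize}
\item[(i)] $a_m^2<a_{m-1}a_{m+1}$;
\item[(ii)] $a_m=0$, $a_{m+1}>0$ and $a_i>0$ for some $i<m$.
\end{itemize}
By the continuity of mixed volumes, it suffices to prove \eqref{det} for $\varepsilon=0$ and some $t$. Then $E=tP$, where $P$ is the unit ball of $\R^m$. The numbers $v_j=V(P[j],B[n+1-j])$ are positive for $j\leq m$ and vanish for $j>m$. Thus \eqref{D2} gives
\begin{gather*}
Q^\alpha_E(E,E)=\sum_{j\leq m-1}a_jv_{j+1}t^{j+1},\qquad
Q^\alpha_E(E,B)=\sum_{j\leq m}a_jv_jt^j,\\
Q^\alpha_E(B,B)=\sum_{j\leq m+1}a_jv_{j-1}t^{j-1}.
\end{gather*}
In case (i), the left side of \eqref{det} equals
\[
(a_{m-1}a_{m+1}-a_m^2)v_m^2t^{2m}+O(t^{2m-1})\quad\mbox{as }t\to\infty.
\]
In case (ii), take the largest $i<m$ with $a_i>0$. Then the left side of \eqref{det} is at least $a_ia_{m+1}v_{i+1}v_mt^{i+1+m}-O(t^{2i})$. In both cases, it is positive for large $t$.
\end{proof}

\section{The reduction of the order}

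In this section, we assume that $(a_j)$ is log-concave, and that $K$ and $L$ are convex bodies satisfying \eqref{Eq} with $\dim K\geq p+1$. We write
\[
\ell=D\Phi_\alpha(K)=D\Phi_\alpha(L),\qquad K_s=(1-s)K+sL,\qquad w=h_L-h_K.
\]

First, we note that $\dim L\geq p+1$ as well. Indeed, for $u\in\Sn$ and a convex body $M$, the number $V([0,u],M[j],B[n-j])$ is positive if and only if the projection of $M$ to $u^\perp$ has dimension at least $j$. By \eqref{D1}, it follows that $D\Phi_\alpha(M)[0,u]>0$ for all $u$ if and only if $\dim M\geq p+1$.

Consequently, every body $M=xK+yL$ with $x,y\geq0$ and $x+y>0$ has dimension at least $p+1$, and
\begin{equation}\label{pos}
D\Phi_\alpha(M)M>0,\qquad Q^\alpha_M(M,M)>0,\qquad D\Psi(M)M>0.
\end{equation}
In particular, $\ell(K)>0$ and $\ell(L)>0$.

\begin{lemma}\label{Seg}
We have $Q^\alpha_{K_s}(w,\cdot)=0$ on $\mathcal D$ for all $0\leq s\leq1$.
\end{lemma}

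\begin{proof}
Consider the polynomial in two variables
\[
g(x,y)=\Phi_\alpha(xK+yL)-\ell(xK+yL).
\]
Both $(1,0)$ and $(0,1)$ are critical points of $g$. By \eqref{pos} and Lemma \ref{AF},
\begin{equation}\label{hess}
D^2g(z)(z,z)>0,\qquad\det D^2g(z)\leq0\qquad\mbox{for }z\in[0,\infty)^2\setminus\{0\}.
\end{equation}

\emph{Step 1. The two critical points are joined by a curve of critical points.}
Let $z(s)=(1-s,s)$ and $e=z'(s)=(-1,1)$. For $0\leq s\leq1$, the function
\[
\frac{d}{dt}g(tz(s))=\sum_j\alpha_jt^jV(K_s[j+1],B[n-j])-\ell(K_s)
\]
is negative at $t=0$, has positive derivative for $t>0$, and tends to $+\infty$. So it has a unique positive zero $t(s)$, which is smooth in $s$, and $t(0)=t(1)=1$. Put
\[
\gamma(s)=t(s)z(s),\qquad H=D^2g(\gamma(s)),\qquad\eta(s)=Dg(\gamma(s))e.
\]
Note that $\gamma'=t'z+te\neq0$. Differentiating the identity $Dg(\gamma)z=0$ and the definition of $\eta$, we get
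\[
t'H(z,z)+tH(z,e)+\eta=0,\qquad\eta'=t'H(z,e)+tH(e,e).
\]
We eliminate $t'$. Since $\det(z,e)=1$, it follows from \eqref{hess} that
\[
\eta'+b\,\eta=\frac{t\det H}{H(z,z)}\leq0,\qquad\mbox{where }b=\frac{H(z,e)}{H(z,z)}.
\]
Hence $\eta(s)\exp\int_0^sb$ is nonincreasing. It vanishes at $s=0$ and $s=1$, so $\eta\equiv0$. Thus $Dg(\gamma)\equiv0$, and therefore
\begin{equation}\label{null}
D^2g(\gamma)(\gamma',\cdot)\equiv0.
\end{equation}

\emph{Step 2. The curve $\gamma$ is a segment.}
Fix $0<s<1$. In the basis $\{z(s),\gamma'(s)\}$, the matrix of $H$ is $\mathrm{diag}(H(z,z),0)$ with $H(z,z)>0$. Hence the derivative of $\det D^2g$ at $\gamma(s)$ in a direction $\xi$ is a positive multiple of $D^3g(\gamma)(\gamma',\gamma',\xi)$. By \eqref{hess} and \eqref{null}, $\det D^2g$ has an interior maximum at $\gamma(s)$. So
\[
D^3g(\gamma)(\gamma',\gamma',\cdot)=0.
\]
Differentiating \eqref{null} now gives $H(\gamma'',\cdot)=0$. As the kernel of $H$ is spanned by $\gamma'$, the vector $\gamma''$ is parallel to $\gamma'$. Thus $\gamma$ lies on the line through $(1,0)$ and $(0,1)$, which means that $t\equiv1$ and $\gamma'=e$.

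Now \eqref{null} reads $Q^\alpha_{K_s}(w,K_s)=Q^\alpha_{K_s}(w,w)=0$. The conclusion follows from \eqref{pos}, Lemma \ref{AF} and Lemma \ref{Ker}.
\end{proof}

\begin{lemma}\label{Red}
If $q\geq2$, then the sequence $(j\alpha'_j)$ is nonzero and log-concave, its first positive term has index $p'\leq p$, and
\[
S_{\alpha'}(K,\cdot)=S_{\alpha'}(L,\cdot).
\]
\end{lemma}

\begin{proof}
We have $j\alpha_j'=ja_{j+1}$, where $a_{n+1}=0$. This is a termwise product of two log-concave sequences, and $p'=\max\{p-1,1\}$. So the first two assertions hold.

By \eqref{Psi} and Lemma \ref{Seg}, we have $D\Psi(K_s)w=0$. Hence $\Psi(K_s)$ equals a constant $c$, and
\begin{equation}\label{ww}
Q^{\alpha'}_{K_s}(w,w)=0.
\end{equation}
Since $K_s=K+sw$, we also find from \eqref{pos} that the polynomial
\[
\lambda(s)=D\Psi(K_s)K=D\Psi(K_s)K_s
\]
is positive on $[0,1]$. We claim that it is constant.

Fix $s_0\in(0,1)$. By the implicit function theorem, there is a smooth function $r(s,\varepsilon)$ near $(s_0,0)$ such that
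\begin{equation}\label{lev}
\Psi\big(K_s+r(s,\varepsilon)K\big)=c+\varepsilon,\qquad r(s,0)=0,\qquad r_\varepsilon(s,0)=\frac1{\lambda(s)}.
\end{equation}
Here $M=K_s+rK=(1-s+r)K+sL$ is a convex body of dimension at least $p+1$ for both signs of $\varepsilon$, and $D\Psi(M)K>0$. Let $X=w+r_sK$. Differentiating the first equation in \eqref{lev} once and twice in $s$, we obtain
\[
D\Psi(M)X=0,\qquad D^2\Psi(M)(X,X)+r_{ss}\,D\Psi(M)K=0.
\]
So $r_{ss}\geq0$ by Lemma \ref{Level}. Since $r_{ss}$ vanishes at $\varepsilon=0$, its derivative in $\varepsilon$ vanishes there too, that is, $(1/\lambda)''=0$. Thus $\lambda$ and $1/\lambda$ are both polynomials on $(0,1)$, and the claim follows.

The claim says that $Q^{\alpha'}_{K_s}(w,K)=\lambda'(s)=0$. Together with \eqref{ww}, this gives $Q^{\alpha'}_{K_s}(w,K_s)=0$. Moreover, $Q^{\alpha'}_{K_s}(K_s,K_s)>0$ because $\dim K_s\geq p'+1$. Applying Lemma \ref{AF} and Lemma \ref{Ker} to $Q^{\alpha'}_{K_s}$, we get $Q^{\alpha'}_{K_s}(w,\cdot)=0$. Therefore
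\[
D\Phi_{\alpha'}(L)-D\Phi_{\alpha'}(K)=\int_0^1Q^{\alpha'}_{K_s}(w,\cdot)\,ds=0,
\]
which proves the lemma in view of \eqref{D1}.
\end{proof}

\section{The proof of the main theorem}

Since \eqref{Eq} is unchanged when $\alpha$ is replaced by $-\alpha$, the equivalence in Theorem \ref{Main} follows from parts (1), (2) and (3).

\begin{proof}[Proof of part (1)]
We use induction on $q$. If $q=1$, then $S_1(K,\cdot)=S_1(L,\cdot)$. As $nS_1(K,\cdot)=\Delta h_K+nh_K$ in the sense of distributions, $h_L-h_K$ is a spherical harmonic of degree one. So $L$ is a translate of $K$. If $q\geq2$, then Lemma \ref{Red} shows that the assumptions of part (1) hold for $\alpha'$, whose last positive term has index $q-1$.
\end{proof}

Next, we prove part (2) by the degree theory. Assume that all $\alpha_j\geq0$ and that $(a_j)$ is not log-concave. Let $m$ and $E$ be given by Lemma \ref{Two}, and let $G=O(m)\times O(n+1-m)$. Every $G$-invariant function on $\Sn$ is even. The support functions
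\[
h_s=(1-s)+sh_E,\qquad0\leq s\leq1,
\]
are $G$-invariant and real analytic, and $W[h_s]>0$. Let
\[
L_sv=F_s^{ij}(v_{ij}+v\delta_{ij})
\]
be the linearized operator of \eqref{F} at $h_s$. It is elliptic and commutes with $G$. Differentiating \eqref{D1}, we have
\begin{equation}\label{sa}
\int_{\Sn}u\,L_sv=(n+1)\,Q^\alpha_{h_s}(u,v),\qquad u,v\in C^2(\Sn),
\end{equation}
so $L_s$ is self-adjoint. Let $\mu_1(s)\geq\mu_2(s)\geq\cdots$ be its eigenvalues on $G$-invariant functions. They tend to $-\infty$, and each is continuous in $s$ by the min-max principle.

\begin{lemma}\label{Index}
We have $\mu_1(0)>0>\mu_2(0)$, and there exists $s_1\in(0,1)$ such that $\mu_2(s_1)>0>\mu_3(s_1)$.
\end{lemma}

\begin{proof}
We first show that all these eigenvalues are simple. A $G$-invariant function depends only on the angle $\theta\in[0,\frac\pi2]$ defined by $|x'|=\cos\theta$, and $L_sv=\mu v$ becomes a regular linear ODE of second order on $(0,\frac\pi2)$. Choose $\theta_0>0$ so small that the Dirichlet problem for $L_s-\mu$ in the thin tube $\{\theta<\theta_0\}\subset\Sn$ has only the zero solution. This is possible by the Poincar\'e inequality. An invariant solution with $v(\theta_0)=0$ then vanishes in the tube, and hence everywhere by the ODE. So the eigenspace has dimension one.

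At the constant function $h_0=1$, we have
\[
L_0=\frac1n\Big(\sum_ja_j\Big)(\Delta+n).
\]
On even functions, the eigenvalues of $\Delta+n$ are $n$, which is simple, and numbers not exceeding $-n-2$. Thus $\mu_1(0)>0>\mu_2(0)$.

By \eqref{det} and \eqref{sa}, the quadratic form of $L_1$ is positive definite on the plane spanned by $1$ and $h_E$. So $\mu_2(1)>0$. Let $s_*$ be the largest zero of $\mu_2$ in $(0,1)$. Then $\mu_3(s_*)<0$ by simplicity, and any $s_1>s_*$ close to $s_*$ has the required property.
\end{proof}

\begin{proof}[Proof of part (2)]
Fix $0<\tau<1$ and define
\[
\mathcal B^{k,\tau}=\{v\in C^{k,\tau}(\Sn):v\mbox{ is $G$-invariant}\}.
\]
We look for a small nonzero solution $v\in\mathcal B^{2,\tau}$ of
\[
\mathcal L(v,s):=F(h_s+v)-F(h_s)=0
\]
for some $s\in[0,s_1]$. Since only small $v$ are involved, we can work with the Leray-Schauder degree.

Choose a constant $\kappa>\max_{s,x}\sum_iF^{ii}_s(x)$. By the maximum principle and the Schauder theory, $L_s-\kappa:\mathcal B^{2,\tau}\to\mathcal B^{0,\tau}$ is invertible, and $\kappa>\mu_1(s)$. By the implicit function theorem and the compactness of $[0,s_1]$, the equation
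\[
\mathcal L(u,s)-\kappa u=-\kappa v
\]
has a unique small solution $u=T(v,s)\in\mathcal B^{2,\tau}$ whenever $s\in[0,s_1]$ and $v$ lies in the closure of
\[
\mathcal O_\delta=\{v\in\mathcal B^{0,\tau}:|v|_{C^{0,\tau}(\Sn)}<\delta\},
\]
provided that $\delta$ is small. The map $T$ is of class $C^1$, $T(0,s)=0$, and $W[h_s+T(v,s)]>0$. As a map into $\mathcal B^{0,\tau}$, it is compact. Its fixed points solve $\mathcal L(v,s)=0$.

The derivative $D_vT(0,s)=\kappa(\kappa-L_s)^{-1}$ has the eigenvalues $\kappa/(\kappa-\mu_i(s))$. They are algebraically simple, because the $\mu_i(s)$ are simple and $L_s$ is self-adjoint. Such an eigenvalue is greater than $1$ exactly when $\mu_i(s)>0$. By Lemma \ref{Index}, $\mathrm{id}-D_vT(0,s)$ is invertible for $s=0$ and $s=s_1$. So, after decreasing $\delta$, the only fixed point in $\overline{\mathcal O}_\delta$ for these two values of $s$ is $v=0$.

The index of a nondegenerate fixed point is $(-1)^\nu$, where $\nu$ is the total algebraic multiplicity of the eigenvalues of the derivative in $(1,\infty)$ (see Section 2.8 in \cite{Ni01}). Hence Lemma \ref{Index} gives
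\[
\deg(\mathrm{id}-T(\cdot,0),\mathcal O_\delta,0)=-1,\qquad
\deg(\mathrm{id}-T(\cdot,s_1),\mathcal O_\delta,0)=1.
\]
By the homotopy invariance of the degree, $T(\cdot,s)$ must have a fixed point $v\in\partial\mathcal O_\delta$ for some $s\in(0,s_1)$.

Thus $h_s$ and $h_s+v$ are distinct even functions with $W[h_s]>0$, $W[h_s+v]>0$ and $F(h_s+v)=F(h_s)$. The right side is real analytic. By the Schauder theory and the analyticity of solutions to analytic elliptic equations \cite{Mo58}, so is $h_s+v$. The convex bodies with these two support functions have the required properties.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $P(r)=\sum_j\alpha_jr^j$ have degree $q$. After a change of sign, we may assume $\alpha_q>0$. Let $R$ be the smallest $r\geq0$ such that $P^{(j)}(r)\geq0$ for all $j\geq1$, and put $\beta_j=P^{(j)}(R)/j!$. Since some $\alpha_j$ is negative, we have $R>0$. Moreover $\beta_q>0$, all $\beta_j\geq0$, and the minimality of $R$ gives $\beta_j=0$ for some $1\leq j<q$.

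The Steiner formula $S_j(K+RB,\cdot)=\sum_{i=0}^j\binom jiR^{j-i}S_i(K,\cdot)$ yields
\begin{equation}\label{St}
S_\alpha(K+RB,\cdot)=P(R)\,S_0+S_\beta(K,\cdot),
\end{equation}
where $S_0$ is the spherical Lebesgue measure. If $\beta_1>0$, then $(j\beta_j)$ has an internal zero, and part (2) gives distinct origin-symmetric bodies $K$ and $L$ with $S_\beta(K,\cdot)=S_\beta(L,\cdot)$. If $\beta_1=0$, the same equality holds for $K=\{0\}$ and a centered segment $L$, since both sides vanish. In either case, \eqref{St} shows that $K+RB$ and $L+RB$ have the same measure $S_\alpha$. This finishes the proof of Theorem \ref{Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The rotation sum formula (see Section 4.4 in \cite{Sch14}) reads
\[
\int_{SO(n+1)}S_n(K+\rho C,\cdot)\,d\rho=\sum_{j=0}^n\alpha_jS_j(K,\cdot),
\]
where
\[
\alpha_j=\binom nj\frac{V(C[n-j],B[j+1])}{\mathrm{Vol}(B)}.
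\]
The term with $j=0$ does not depend on $K$, and $\alpha_n=1$. The mixed volumes $V(C[n-j],B[j+1])$ are positive exactly for $j\geq n-\dim C$, and they form a log-concave sequence by the Alexandrov-Fenchel inequality. The sequence $j\binom nj$, $1\leq j\leq n$, is log-concave as well. So $(j\alpha_j)$ is log-concave, and Theorem \ref{Main} (1) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al37} A. D. Alexandrov, \emph{Zur Theorie der gemischten Volumina von konvexen K\"orpern II}, Mat. Sb. (N.S.) 2 (1937), 1205--1238.

\bibitem{BH20} P. Br\"and\'en and J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020), 821--891.

\bibitem{CM26} C. Cabezas-Moreno, \emph{On a question by Firey concerning uniqueness}, arXiv:2609.10238.

\bibitem{Ch23} L. Chen, \emph{Non-normalized solutions to the horospherical Minkowski problem}, arXiv preprint, 2023.

\bibitem{FJ38} W. Fenchel and B. Jessen, \emph{Mengenfunktionen und konvexe K\"orper}, Danske Vid. Selsk. Mat.-Fys. Medd. 16 (1938), no. 3.

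\bibitem{Fi74} W. J. Firey, \emph{Kinematic measures for sets of support figures}, Mathematika 21 (1974), 270--281.

\bibitem{GZ21} P. Guan and X. Zhang, \emph{A class of curvature type equations}, arXiv:1909.03645.

\bibitem{Iv23} M. N. Ivaki, \emph{Uniqueness of solutions to a class of non-homogeneous curvature problems}, arXiv:2307.06252.

\bibitem{Kr64} M. A. Krasnosel'skii, \emph{Topological methods in the theory of nonlinear integral equations}, Pergamon Press, 1964.

\bibitem{Li89} Y. Y. Li, \emph{Degree theory for second order nonlinear elliptic operators and its applications}, Comm. Partial Differential Equations 14 (1989), 1541--1578.

\bibitem{Mo58} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem{Ne60} Z. Nehari, \emph{On a class of nonlinear second-order differential equations}, Trans. Amer. Math. Soc. 95 (1960), 101--123.

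\bibitem{Ni01} L. Nirenberg, \emph{Topics in nonlinear functional analysis}, Courant Lecture Notes 6, Amer. Math. Soc., 2001.

\bibitem{RSW} J. Ross, H. S\"uss and T. Wannerer, \emph{Dually Lorentzian polynomials}, arXiv:2304.08399.

\bibitem{RT23} J. Ross and M. Toma, \emph{Hodge-Riemann relations for Schur classes of ample vector bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023), 197--241.

\bibitem{Sch76} R. Schneider, \emph{Bestimmung eines konvexen K\"orpers durch gewisse Ber\"uhrma\ss e}, Arch. Math. 27 (1976), 99--105.

\bibitem{Sch14} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, second edition, Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
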